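\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand\R{{\mathbb R}}
\newcommand\D{{\mathcal D}}
\newcommand\one{{\mathbf 1}}
\newcommand\e{{\varepsilon}}
\DeclareMathOperator{\Ai}{Ai}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rmq}{Remark}[section]

\begin{document}

\title[Strichartz estimates on a 2D model convex domain]{A short proof of sharp
Strichartz estimates for the wave equation on a 2D model convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Strichartz estimates of Ivanovici, Lebeau and
Planchon on the two-dimensional Friedlander domain, with no parametrix for
reflected waves and no analysis of caustics. Airy modes are grouped by the
distance from their turning point to the point of observation. Each group is
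handled by the boundaryless Strichartz estimate for short times, and by van der
Corput's second derivative test for long times. The argument also lowers the
loss from $1/9$ to the optimal value $1/10$, endpoint included.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Omega$ be a Riemannian manifold of dimension $d$, possibly with boundary,
and let $\Delta$ be a Laplace operator on $\Omega$. This paper is about the
space-time integrability of solutions of
\begin{equation}\label{WE}
(\partial_t^2-\Delta)u=0\ \text{ in }\Omega,\qquad
(u,\partial_tu)|_{t=0}=(u_0,u_1),\qquad Bu=0\ \text{ on }\partial\Omega,
\end{equation}
where $B$ is the Dirichlet or the Neumann condition. A wave of frequency $1/h$
may saturate Sobolev's inequality at one instant, but it cannot do so for long.
Strichartz estimates express this by the bound, uniform in $0<h<1$,
\begin{equation}\label{stri}
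h^{\beta}\|\chi(hD_t)u\|_{L^q([0,T],L^r(\Omega))}
\le Ch\bigl(\|u_0\|_{H^1}+\|u_1\|_{L^2}\bigr),\qquad
\beta=d\Bigl(\frac12-\frac1r\Bigr)-\frac1q .
\end{equation}
Here $D_t=-i\partial_t$, $\chi\in C_0^\infty((0,\infty))$, and $H^1$ is the form
domain of $-\Delta$. On $\R^d$ and on compact manifolds without boundary
\cite{Kap,MSS}, \eqref{stri} holds in the range
\begin{equation}\label{adm}
\frac1q\le\Bigl(\frac{d-1}2-\kappa\Bigr)\Bigl(\frac12-\frac1r\Bigr),\qquad q>2,
\end{equation}
with $\kappa=0$. We call $\kappa$ the loss.

The effect of a boundary depends on its curvature. Smith and Sogge \cite{SS95}
showed that Dirichlet waves outside a strictly convex obstacle suffer no loss.
Inside a convex domain a ray may be reflected arbitrarily often in unit time,
and Ivanovici \cite{Iv} showed that some loss is then unavoidable. For $d=2$,
Blair, Smith and Sogge \cite{BSS} obtained $\kappa=1/6$ on any compact surface
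with boundary. Following \cite{SS07,Tat}, they add up estimates on time
intervals so short that a wave packet is reflected at most once.

The standard model of a strictly convex domain is Friedlander's,
\[
\Omega_2=\{(x,y)\in\R^2:\ x>0\},\qquad \Delta_F=\partial_x^2+(1+x)\partial_y^2,
\]
with the measure $dx\,dy$. For this model with the Dirichlet condition,
Ivanovici, Lebeau and Planchon found the optimal dispersive estimate in
\cite{ILP14}; it gives $\kappa=1/4$. In \cite[Theorem 1]{ILP} they proved
\eqref{stri} with $\kappa=1/9$, which means $q\ge36/7$ when $r=\infty$. In
\cite{ILPc} they showed that \eqref{stri} fails outside the range given by
$\kappa=1/10$.

The proof in \cite{ILP} writes the Green function as a sum of reflected waves,
counts how many of them overlap, locates their swallowtail singularities by
degenerate stationary phase, and treats the smallest angles separately with
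gallery modes. Our purpose is to give a proof that needs none of these steps. It
turns out to reach the optimal range.

\begin{thm}\label{main}
Let $\Omega=\Omega_2$ and $\Delta=\Delta_F$, with the Dirichlet or the Neumann
condition. For every $T<\infty$, the estimate \eqref{stri} holds for all
$q,r\in[2,\infty]$ such that
\begin{equation}\label{range}
\frac1q\le\Bigl(\frac12-\frac1{10}\Bigr)\Bigl(\frac12-\frac1r\Bigr).
\end{equation}
This includes the pair $(q,r)=(5,\infty)$.
\end{thm}

Since $1/10<1/9$, Theorem \ref{main} contains \cite[Theorem 1]{ILP}. By
\cite{ILPc}, the range \eqref{range} cannot be enlarged in the Dirichlet case.
To our knowledge, the pairs between the two ranges were open.

Each eigenmode of $\Delta_F$ corresponds to rays bouncing between the boundary
and a turning point $x=\alpha$. We group the modes with
$\alpha\in[\gamma,\gamma+\sigma^2)$ and observe them at distance about
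$\sigma^2$ from this interval. The rays visit such a layer once in each period,
of length about $\sqrt\gamma$, and stay there for a time about $\sigma$. The
proof has three steps.
\begin{itemize}
\item The modes are Airy functions, so they also solve the wave equation for
$x<0$. After a cut-off to the layer, the Strichartz estimate without boundary
applies. It controls the supremum over the layer during one period, both in
$L^5_t$ and in $L^2_t$.
\item For $|t|\gg\gamma/\sigma$, the phase of each single mode is non-degenerate
in the tangential frequency. This gives decay like $|t|^{-1/2}$, with no need
for cancellation between modes.
\item For time differences below $\gamma/\sigma$ we add up the $L^5_t$ bounds.
For larger ones we interpolate the decay with the $L^2_t$ bound. The result
gains a power of $\min(\gamma/\sigma,\sigma/\gamma)$, and the layers can be
summed.
\end{itemize}

Several of these devices have a history. The spectral setting and the dyadic
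localization $\alpha\sim\gamma$ are those of \cite{ILP14,ILP}. Balancing a gain
from angular localization against the number of time intervals is the mechanism
of \cite{SS07,BSS}, also used in \cite{ILP}. Oscillatory integrals are estimated
one mode at a time in \cite{Iv} and, for sources very close to the boundary, in
\cite{ILP14}. Blair \cite{Bl} derives Strichartz estimates from energy bounds in
thin layers along a concave boundary, and local energy bounds are used to
square-sum short time estimates in \cite{BGH}. Interpolation on dyadic pieces of
the kernel goes back to Tomas \cite{To}; see also \cite{KT}. What we add is the
choice of layers attached to the turning point, and the splitting of time at
$\gamma/\sigma$.

No result on waves in domains with boundary is used in the proof. Besides
textbook analysis and the asymptotics of the Airy function, we quote only the
classical estimate \eqref{free} on $\R^2$. We write $A\lesssim B$ if $A\le CB$
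with $C$ depending only on $\chi,q,r,T$, and $A\sim B$ if $A\lesssim B\lesssim
A$. Throughout, $\lambda=1/h$ and $\Box=\partial_t^2-\Delta_F$.

\section{The half-wave propagator: spectral analysis and decomposition into layers}

We begin with the classical properties of the Airy function
\cite[\S\S9.7, 9.9]{NIST}. For $z>0$ and $j=0,1,2$,
\begin{gather}
|\Ai^{(j)}(-z)|\lesssim(1+z)^{j/2-1/4},\qquad |\Ai^{(j)}(z)|\lesssim e^{-z},
\label{A1}\\
\Ai(-z)=\sum_\pm a_\pm(z)e^{\pm\frac23iz^{3/2}},\qquad
|a_\pm(z)|+z|a_\pm'(z)|\lesssim z^{-1/4}.\label{A2}
\end{gather}
Let $-\omega_k$, with $1<\omega_1<\omega_2<\cdots$, be the zeros of $\Ai$ in the
Dirichlet case and of $\Ai'$ in the Neumann case. Put
$n_k=\int_{-\omega_k}^\infty\Ai^2=\omega_k\Ai(-\omega_k)^2+\Ai'(-\omega_k)^2$.
In both cases
\begin{equation}\label{A3}
\omega_k\sim k^{2/3},\qquad \omega_{k+1}-\omega_k\sim\omega_k^{-1/2},\qquad
n_k\sim\omega_k^{1/2}.
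\end{equation}

\subsection{Airy modes and reduction to the endpoint}
At tangential frequency $\theta>0$, the operator $-\Delta_F$ acts as
$-\partial_x^2+(1+x)\theta^2$. The potential tends to infinity, so the
eigenfunctions form an orthonormal basis of $L^2(\R_+)$. Solving Airy's
equation, one finds the eigenfunctions $e_k$ and the eigenvalues $\tau_k^2$:
\[
e_k(x,\theta)=\frac{\theta^{1/3}}{\sqrt{n_k}}
\Ai\bigl(\theta^{2/3}(x-\alpha_k)\bigr),\qquad
\tau_k(\theta)=\theta\sqrt{1+\alpha_k},\qquad
\alpha_k(\theta)=\omega_k\theta^{-2/3}.
\]
The turning point $\alpha_k$ decreases with $\theta$, and $\tau_k$ increases.

With $P=\sqrt{-\Delta_F}$, the solution of \eqref{WE} satisfies
$\chi(hD_t)u=e^{itP}f$, where
\[
f=\tfrac12\chi(hP)(u_0-iP^{-1}u_1),\qquad
\|f\|_{L^2}\lesssim h\bigl(\|u_0\|_{H^1}+\|u_1\|_{L^2}\bigr).
\]
Negative $\theta$ are reduced to positive ones by $y\mapsto-y$. Fix $K$ with
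$\operatorname{supp}\chi\subset[1/K,K]$. From now on $u$ denotes a wave of the
form
\begin{equation}\label{wave}
u(t,x,y)=\sum_{k\ge1}\int_0^\infty e^{i(y\theta+t\tau_k(\theta))}
c_k(\theta)e_k(x,\theta)\,d\theta,\qquad
\|c\|^2:=\sum_k\|c_k\|_{L^2}^2,
\end{equation}
where $c_k(\theta)=0$ unless $\lambda/K\le\tau_k(\theta)\le K\lambda$. We must
prove $\|u\|_{L^q([0,T],L^r)}\lesssim\lambda^\beta\|c\|$. By time translation we
take $T=1$, and by density we assume that only finitely many $c_k$ are nonzero.
Then $\theta$ stays in a compact subset of $(0,K\lambda]$, and \eqref{wave}
defines a smooth solution of $\Box u=0$ \emph{on all of $\R^3$}. The $L^2_y$
norms of $u$ and of its derivatives decay exponentially as $x\to+\infty$.

Let $v$ be a function on $X=[x_0,\infty)\times\R$ with tangential frequencies
$|\theta|\lesssim\lambda$. For $\mu>0$ and $2\le r<\infty$,
\begin{equation}\label{sob}
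\|v\|_{L^\infty(X)}\lesssim(\lambda\mu)^{1/r}
\bigl(\|v\|_{L^r(X)}+\mu^{-1}\|\partial_xv\|_{L^r(X)}\bigr).
\end{equation}
Indeed, Bernstein's inequality gives
$|v(x,y)|\lesssim\lambda^{1/r}\|v(x,\cdot)\|_{L^r_y}$. The last norm is at most
$\int_x^{x+1/\mu}(\mu\|v\|_{L^r_y}+\|\partial_xv\|_{L^r_y})\,dx'$, and H\"older's
inequality yields \eqref{sob}.

Orthogonality of the modes and $\|\partial_xu\|_{L^2}\le\|Pu\|_{L^2}$ give
\begin{equation}\label{energy}
\|u(t)\|_{L^2(\Omega_2)}+\lambda^{-1}\|\partial_xu(t)\|_{L^2(\Omega_2)}
\lesssim\|c\|.
\end{equation}
By \eqref{sob} with $r=2$ and $\mu=\lambda$, also
$\|u(t)\|_{L^\infty(\Omega_2)}\lesssim\lambda\|c\|$. The range \eqref{range} is
the triangle with vertices $(1/q,1/r)=(0,1/2)$, $(0,0)$ and $(1/5,0)$, and we
have just treated the first two. By H\"older's inequality, Theorem \ref{main}
reduces to
\begin{equation}\label{goal}
\|u\|_{L^5([0,1],L^\infty(\Omega_2))}\lesssim\lambda^{4/5}\|c\|.
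\end{equation}

\subsection{A decomposition into layers}
For $\theta\le K\lambda$ we have $\alpha_k\ge(K\lambda)^{-2/3}$. Fix a power of
two $\delta\le1/2$ such that $\delta\sim\lambda^{-2/3}$ and
$\delta\le(K\lambda)^{-2/3}$. Let $\D$ be the finite set of dyadic intervals
$[m2^{-n},(m+1)2^{-n})$ that lie in $[\delta,1)$ and have length at least
$\delta$. We write each $I\in\D$ as
\[
I=[\gamma,\gamma+\sigma^2).
\]
These intervals describe tangential waves. Transverse waves are described by the
single interval $I_\infty=[1,\infty)$, for which we set $\gamma=\sigma=1$. In
all cases
\begin{equation}\label{param}
\sigma^2\le\gamma\le1,\qquad \lambda\sigma^3\gtrsim1.
\end{equation}
For $I\in\D\cup\{I_\infty\}$, the set
\[
\Theta_k=\Theta_k(I)=\{\theta>0:\ \lambda/K\le\tau_k(\theta)\le K\lambda,\
\alpha_k(\theta)\in I\}
\]
is an interval. Let $u_I$ be the wave \eqref{wave} with coefficients
$c^I_k=\one_{\Theta_k}c_k$. On $\Theta_k$,
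\begin{equation}\label{size}
\omega_k\theta^{4/3}=\frac{\alpha_k}{1+\alpha_k}\tau_k^2\sim\gamma\lambda^2,
\qquad\text{and}\quad \theta\sim\lambda\ \text{ if }I\in\D.
\end{equation}

We now choose where $u_I$ is observed. For $I\in\D$, let
$3I=[\gamma-\sigma^2,\gamma+2\sigma^2)$. The dyadic parent $\hat I$ of $I$
belongs to $\D$ unless $\gamma=\sigma^2$. Define $J_I=A_I\setminus B_I$, where
\[
A_I=\begin{cases}3\hat I&\text{if }\gamma>\sigma^2,\\
[0,\infty)&\text{if }\gamma=\sigma^2,\end{cases}\qquad\qquad
B_I=\begin{cases}3I&\text{if }\sigma^2>\delta,\\
\emptyset&\text{if }\sigma^2=\delta.\end{cases}
\]
The intervals of $\D$ that contain a given $\alpha\in[\delta,1)$ form a chain,
which starts with $\gamma=\sigma^2$ and ends with $\sigma^2=\delta$. Along this
chain the sets $J_I$ partition $[0,\infty)$. Therefore
\begin{equation}\label{decomp}
u=u_{I_\infty}+\sum_{I\in\D}\one_{J_I}(x)\,u_I\qquad\text{for }x\ge0.
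\end{equation}
Finally, for $I\in\D\cup\{I_\infty\}$ put
\[
x_I=\max(0,\gamma-3\sigma^2),\qquad X_I=[x_I,\infty)\times\R.
\]
Since $3\hat I\subset[\gamma-3\sigma^2,\gamma+4\sigma^2)$, we have
$J_I\times\R\subset X_I$ for every $I\in\D$.

\section{The two time regimes in a layer}

This section proves two propositions. The first covers one period of the
bouncing motion. Its form, a sum of squares, reflects the fact that a ray spends
only a time about $\sigma$ in the layer.

\begin{prop}\label{short}
Let $I\in\D\cup\{I_\infty\}$ and $t_0\in\R$. For integers
$0\le\nu<\sqrt\gamma/\sigma$, put $t_\nu=t_0+\nu\sigma$ and
$S_\nu=[t_\nu,t_\nu+\sigma]$. Then
\[
\sum_\nu\|u_I\|_{L^5(S_\nu,L^\infty(X_I))}^2
\lesssim\lambda^{8/5}\sigma^{1/5}\|c^I\|^2.
\]
\end{prop}

The second concerns the localized Green function
\[
G_I(t,x,x',y)=\sum_k\int_{\Theta_k}e^{i(y\theta+t\tau_k(\theta))}
e_k(x,\theta)e_k(x',\theta)\,d\theta.
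\]

\begin{prop}\label{long}
There is $C_0\ge1$, depending only on $K$, such that for $I\in\D$,
$x,x'\in J_I$, $y\in\R$ and $|t|\ge C_0\gamma/\sigma$,
\[
|G_I(t,x,x',y)|\lesssim\lambda^{3/2}\gamma^{1/2}\sigma^{-1}|t|^{-1/2}.
\]
\end{prop}

\subsection{Short times: $|t|\lesssim\sqrt\gamma$}
We use the Strichartz estimate without boundary for the pair $(5,10)$, in the
following form \cite{Kap,MSS,Sm,Tat}. Let $p\in C^\infty(\R)$ be positive, and
constant outside a compact set. Then the solutions of
$(\partial_t^2-\partial_x^2-p(x)\partial_y^2)v=0$ on $\R\times\R^2$ satisfy
\begin{equation}\label{free}
\|v\|_{L^5([0,3],L^{10}(\R^2))}\le
C_p\bigl(\|v(0)\|_{H^{3/5}(\R^2)}+\|\partial_tv(0)\|_{H^{-2/5}(\R^2)}\bigr).
\end{equation}
We need this for a single function $p$, chosen so that $p(x)=1+x$ when
$1/4\le1+x\le1$. The next lemma puts \eqref{free} in a convenient form. Set
\[
N_\lambda(F)=\|F\|_{L^1(\R,L^2(\R^2))}
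+\lambda^{-1}\|\partial_tF\|_{L^1(\R,L^2(\R^2))}.
\]

\begin{lemma}\label{lemfree}
Let $w\in C^\infty(\R^3)$ be supported in $\{x\ge-1/2\}$ and in a time interval
of length $3$. Assume that $w$ and its derivatives, multiplied by any power of
$x$, are in $L^2(\R^3)$. Then, uniformly in $\lambda\ge1$,
\begin{equation}\label{inhom}
\|\partial_tw\|_{L^5(\R,L^{10}(\R^2))}\lesssim\lambda^{3/5}N_\lambda(\Box w).
\end{equation}
\end{lemma}

\begin{proof}
Let the time interval be $[0,3]$. Suppose first that $1/4\le1+x\le1$ on the
support of $w$, in place of $x\ge-1/2$. Then
$F=\Box w=(\partial_t^2-\partial_x^2-p\partial_y^2)w$. Split $F=F_0+F_1$, where
$F_0$ has spatial frequencies at most $\lambda$ and $F_1$ has the others. Let
$W(t)g$ be the solution in \eqref{free} with data $(0,g)$, so that $W'(t)g$ is
the one with data $(g,0)$. By Duhamel's formula and an integration by parts,
\[
\partial_tw(t)=\int_0^t\bigl(W'(t-s)F_0(s)+W(t-s)\partial_sF_1(s)\bigr)\,ds.
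\]
We have $\|F_0\|_{H^{3/5}}\lesssim\lambda^{3/5}\|F\|_{L^2}$ and
$\|\partial_sF_1\|_{H^{-2/5}}\lesssim\lambda^{-2/5}\|\partial_sF\|_{L^2}$. So
\eqref{inhom} follows from \eqref{free} and Minkowski's inequality.

Suppose next that $R/4\le1+x\le R$ on the support, with $R\ge1$. The operator
$\Box$ is homogeneous under $(t,1+x,y)\mapsto(Rt,R(1+x),R^{3/2}y)$. The first
case, applied to the rescaled function with $R\lambda$ in place of $\lambda$,
gives
\[
R^{11/20}\|\partial_tw\|_{L^5L^{10}}
\lesssim(R\lambda)^{3/5}R^{-1/4}N_\lambda(\Box w).
\]
This is \eqref{inhom} with an extra factor $R^{-1/5}$.

In general, write $w=\sum_R\psi_Rw$ over $R=1,2,4,\dots$, where
$\psi_R(x)=\psi((1+x)/R)$ is a smooth partition of unity on $x\ge-1/2$ and
$\operatorname{supp}\psi\subset[1/4,1]$. Then
\[
\Box(\psi_Rw)=\psi_R\Box w-2\psi_R'\partial_xw-\psi_R''w.
\]
Since $1+x>0$ on the support of $w$, the energy inequality bounds
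$\partial_xw$ and $\partial_tw$, hence also $w$, in $L^\infty L^2$ by
$C\|\Box w\|_{L^1L^2}$. The same holds with $\partial_tw$ in place of $w$. Thus
$N_\lambda(\Box(\psi_Rw))\lesssim N_\lambda(\Box w)$, and we sum the factors
$R^{-1/5}$.
\end{proof}

We shall cut $u_I$ off in the strip $\Sigma_I=[x_I-\sigma^2/2,x_I]\times\R$,
which may lie outside $\Omega_2$. The errors are controlled by orthogonality in
time.

\begin{lemma}\label{lemloc}
Let $I\in\D\cup\{I_\infty\}$ and let $S$ be an interval of length
$4\sqrt\gamma$. Then
\[
\|\partial_x^ju_I\|_{L^2(S\times E)}\lesssim\sigma^{1/2}(\sigma\lambda)^j\|c^I\|
\]
for $E=X_I$ and $j=0,1$, and for $E=\Sigma_I$ and $j=0,1,2$.
\end{lemma}

\begin{proof}
Fix $\theta\le K\lambda$ and put $\ell=\sqrt\gamma\,\lambda^2/\theta^2$, so that
$|S|\lesssim\ell$. If $\theta\in\Theta_k\cap\Theta_l$ and $k<l$, then by
\eqref{A3} and \eqref{size},
\[
\tau_l-\tau_k=\frac{\theta^{4/3}(\omega_l-\omega_k)}{\tau_l+\tau_k}
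\gtrsim\frac{\theta^{4/3}}{\lambda\omega_k^{1/2}}\sim\frac1\ell .
\]
Hence, for sums over the indices $k$ with $\theta\in\Theta_k$,
\[
\int_S\Bigl|\sum_kg_ke^{it\tau_k}\Bigr|^2dt\lesssim\ell\sum_k|g_k|^2.
\]
To see this, majorize $\one_S$ by a multiple of a Fej\'er kernel, with integral
$O(\ell)$, whose Fourier transform vanishes at all nonzero differences
$\tau_l-\tau_k$, and expand the square. Since
$\ell/n_k\sim\lambda\theta^{-4/3}$, Plancherel's theorem in $y$ now gives, for
every $x\in\R$,
\[
\int_S\int_\R|\partial_x^ju_I|^2\,dy\,dt\lesssim
\sum_k\int_{\Theta_k}|c_k|^2Q_k\,d\theta,\qquad
Q_k=\lambda\theta^{(4j-2)/3}
\bigl|\Ai^{(j)}\bigl(\theta^{2/3}(x-\alpha_k)\bigr)\bigr|^2.
\]

If $I\in\D$, then $\theta\sim\lambda$, and $x-\alpha_k\ge-5\sigma^2$ on
$\Sigma_I\cup X_I$. By \eqref{A1} and \eqref{param},
\[
\int_{x_I-\sigma^2/2}^\infty Q_k\,dx\lesssim
\lambda^{(4j-1)/3}\int_{-5\theta^{2/3}\sigma^2}^\infty|\Ai^{(j)}|^2
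\lesssim\lambda^{(4j-1)/3}(\lambda^{2/3}\sigma^2)^{j+1/2}
=\sigma(\sigma\lambda)^{2j}.
\]
This proves both claims for $I\in\D$.

If $I=I_\infty$, the claim on $X_I$ follows from \eqref{energy}. On $\Sigma_I$
we have $-1/2\le x\le0$ and $\alpha_k\ge1$, so that
$\theta^{2/3}(\alpha_k-x)\sim\omega_k$. By \eqref{A1} and \eqref{size},
$Q_k\lesssim\lambda(\omega_k\theta^{4/3})^{j-1/2}\sim\lambda^{2j}$ there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{short}]
Take $\rho\in C_0^\infty((-1,2))$ equal to $1$ on $[0,1]$, and
$\zeta\in C^\infty(\R)$ equal to $0$ on $(-\infty,-1/2]$ and to $1$ on
$[0,\infty)$. Let $v$ be the wave with coefficients $c_k^I/(i\tau_k)$, so that
$\partial_tv=u_I$. For $j\in\{0,1\}$ set
\[
w_\nu=\phi_\nu\,\partial_x^jv,\qquad
\phi_\nu(t,x)=\rho\Bigl(\frac{t-t_\nu}\sigma\Bigr)
\zeta\Bigl(\frac{x-x_I}{\sigma^2}\Bigr).
\]
Lemma \ref{lemfree} applies to $w_\nu$, and $\partial_tw_\nu=\partial_x^ju_I$ on
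$S_\nu\times X_I$. From $\Box v=0$ and $\Box\partial_xv=\partial_y^2v$ we get
\[
\Box w_\nu=\bigl(2(\partial_t\phi_\nu)\partial_t+(\partial_t^2\phi_\nu)
-2(\partial_x\phi_\nu)\partial_x-(\partial_x^2\phi_\nu)\bigr)\partial_x^jv
+j\phi_\nu\partial_y^2v.
\]
The time supports of the $\phi_\nu$ have bounded overlap and lie in one interval
of length $4\sqrt\gamma$. The only term that may contain two $x$-derivatives of
$v$ is supported in $\Sigma_I$. Moreover $\partial_t^a\partial_y^bv$ is a wave
of the same form as $u_I$, with coefficients of norm
$\lesssim\lambda^{a+b-1}\|c^I\|$. So Lemma \ref{lemloc} bounds the five terms in
$\ell^2_\nu L^2(\R^3)$ by $C\sigma^{1/2}\lambda^{-1}(\sigma\lambda)^j\|c^I\|$
times, respectively,
\[
\lambda/\sigma,\qquad\sigma^{-2},\qquad\lambda/\sigma,\qquad\sigma^{-4},\qquad
\lambda/\sigma.
\]
By \eqref{param}, each of these factors is $\lesssim\lambda/\sigma$. One more
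time derivative costs a factor $\lambda+1/\sigma\lesssim\lambda$. Passing from
$L^2_t$ to $L^1_t$ on the support of $\phi_\nu$ gains $\sigma^{1/2}$. Hence
\[
\sum_\nu N_\lambda(\Box w_\nu)^2\lesssim(\sigma\lambda)^{2j}\|c^I\|^2,
\]
and Lemma \ref{lemfree} gives
\[
\sum_\nu\|\partial_x^ju_I\|^2_{L^5(S_\nu,L^{10}(X_I))}
\lesssim\lambda^{6/5}(\sigma\lambda)^{2j}\|c^I\|^2,\qquad j=0,1.
\]
We conclude by \eqref{sob} with $r=10$ and $\mu=\sigma\lambda$, since
$\lambda^{6/5}(\sigma\lambda^2)^{1/5}=\lambda^{8/5}\sigma^{1/5}$.
\end{proof}

\subsection{Long times: $|t|\gtrsim\gamma/\sigma$}
For a $C^1$ function $b$ on a bounded interval, put
$\|b\|_V=\sup|b|+\int|b'|$. This norm is submultiplicative. Van der Corput's
lemma \cite[Chapter VIII, \S1.2]{St} states that if $\Phi$ is real and
$|\Phi''|\ge M>0$ on the interval, then
$|\int e^{i\Phi}b|\le CM^{-1/2}\|b\|_V$ with an absolute constant $C$.

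\begin{proof}[Proof of Proposition \ref{long}]
Fix $k$ and $x\in J_I$, and put $Z=\lambda^{2/3}\sigma^2\gtrsim1$. The function
\[
z(\theta)=\omega_k-\theta^{2/3}x=\theta^{2/3}(\alpha_k-x)
\]
is monotone. We claim that, on $\Theta_k$, $\Ai(-z(\theta))$ is a sum of at most
two terms $be^{i\varphi}$, with $\varphi$ real and
\begin{equation}\label{claim}
\|b\|_V\lesssim Z^{-1/4},\qquad |\varphi''|\lesssim\frac{\gamma^2}{\sigma\lambda}.
\end{equation}
If $x<\gamma-\sigma^2$, then $\sigma^2\le\alpha_k-x\le4\sigma^2$, so $z\sim Z$.
We use \eqref{A2}, with $b=a_\pm(z)$ and $\varphi=\pm\frac23z^{3/2}$. The bound
on $b$ follows from the monotonicity of $z$, and since
$0\le x\le\alpha_k\le2\gamma$,
\[
|\varphi''|=\frac{2x\alpha_k}{9\theta\sqrt{\alpha_k-x}}
\lesssim\frac{\gamma^2}{\sigma\lambda}.
\]
If $x\ge\gamma-\sigma^2$, we take $b=\Ai(-z)$ and $\varphi=0$. By the definition
of $J_I$ there are two possibilities. Either $\sigma^2=\delta$, and then
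$Z\sim1$ and $z\le C$; or $x\ge\gamma+2\sigma^2$, and then $-z\gtrsim Z$. In
both, \eqref{claim} follows from \eqref{A1} and the monotonicity of $z$.

Apply \eqref{claim} at $x$ and at $x'$. The $k$-th term of $G_I$ becomes a sum
of at most four integrals $\int_{\Theta_k}e^{i\Phi}b\,d\theta$. By \eqref{size}
we have $\omega_k\sim\gamma\lambda^{2/3}$, and so
\[
\|b\|_V\lesssim\lambda^{2/3}\omega_k^{-1/2}Z^{-1/2}\sim\frac1{\sigma\sqrt\gamma},
\qquad |\Phi''-t\tau_k''|\lesssim\frac{\gamma^2}{\sigma\lambda}.
\]
On the other hand,
\[
-\tau_k''(\theta)=\frac{\alpha_k(1+2\alpha_k)}{9\theta(1+\alpha_k)^{3/2}}
\sim\frac\gamma\lambda .
\]
Thus $|\Phi''|\gtrsim|t|\gamma/\lambda$ when $|t|\ge C_0\gamma/\sigma$ and $C_0$
is large. By \eqref{A3}, $\Theta_k$ is empty unless
$k\lesssim\lambda\gamma^{3/2}$. Van der Corput's lemma and the triangle
inequality in $k$ give
\[
|G_I|\lesssim\lambda\gamma^{3/2}\cdot\frac1{\sigma\sqrt\gamma}\cdot
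\Bigl(\frac\lambda{|t|\gamma}\Bigr)^{1/2}
=\lambda^{3/2}\gamma^{1/2}\sigma^{-1}|t|^{-1/2}.\qedhere
\]
\end{proof}

\section{Strichartz estimates}

We now prove \eqref{goal}. For the transverse part $u_{I_\infty}$ it is
Proposition \ref{short} with $\gamma=\sigma=1$. It remains to estimate the sum
over $\D$ in \eqref{decomp}.

\subsection{A single layer}

\begin{prop}\label{layer}
For $I\in\D$, put $\e_I=\min(\gamma/\sigma,\sigma/\gamma)^{1/20}$ and
$M_I(t)=\sup_{J_I\times\R}|u_I(t,\cdot)|$. Then
\[
\|M_I\|_{L^5([0,1])}\lesssim\e_I\lambda^{4/5}\|c^I\|.
\]
\end{prop}

\begin{proof}
Since $u_I$ is continuous, there is a measurable map
$t\mapsto(x(t),y(t))\in J_I\times\R$ along which $|u_I|\ge M_I/2$. It is
therefore enough to bound, uniformly over all such maps, the linear operator
\[
U:\bigoplus_kL^2(\Theta_k)\to L^5([0,1]),\qquad (Uc^I)(t)=u_I(t,x(t),y(t)).
\]
We have $\|U\|^2=\|UU^*\|_{L^{5/4}\to L^5}$, and the kernel of $UU^*$ is
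$G_I(t-s,x(t),x(s),y(t)-y(s))$.

Put $t_*=\gamma/\sigma$, so that $t_*\ge\sqrt\gamma$. On an interval of length
$\sqrt\gamma$, Proposition \ref{short} bounds $\|Uc^I\|_{L^5}^2$ by
$C\lambda^{8/5}\sigma^{1/5}\|c^I\|^2$. By H\"older's inequality on each $S_\nu$,
it also bounds $\|Uc^I\|_{L^2}^2$ by $C\lambda^{8/5}\sigma^{4/5}\|c^I\|^2$. An
interval $S\subset[0,1]$ of length $L\ge\sqrt\gamma$ is covered by at most
$2L/\sqrt\gamma$ such intervals. Hence
\begin{align}
\|\one_SU\|^2_{\to L^5}&\lesssim(L/\sqrt\gamma)^{2/5}\lambda^{8/5}\sigma^{1/5}
=\lambda^{8/5}(L^2/t_*)^{1/5},\label{L5}\\
\|\one_SU\|^2_{\to L^2}&\lesssim(L/\sqrt\gamma)\,\lambda^{8/5}\sigma^{4/5}.
\label{L2}
\end{align}
Let $L_0$ be the power of two with $C_0t_*\le L_0<2C_0t_*$. If $L_0\ge1$, then
$t_*\gtrsim1$, and \eqref{L5} with $L=1$ proves the proposition.

Suppose that $L_0<1$, so that $\e_I^2=t_*^{1/10}$. Call two dyadic intervals of
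the same length neighbors if they are equal or adjacent. We partition $[0,1)^2$
into dyadic squares $S\times S'$, arranged in the following families:
\begin{itemize}
\item the near family, where $S$ and $S'$ are neighbors of length $L_0$;
\item for each dyadic $L\in[L_0,1)$, a far family, where $S$ and $S'$ have
length $L$ and are not neighbors, but their parents are.
\end{itemize}
This splits $UU^*$ into blocks $(\one_SU)(\one_{S'}U)^*$. Within one family,
each $S$ and each $S'$ occurs at most three times. Since
$\ell^{5/4}\subset\ell^5$, the $L^{5/4}\to L^5$ norm of the sum over a family is
at most a constant times the largest norm of its blocks.

By \eqref{L5}, a near block has norm $\lesssim\lambda^{8/5}t_*^{1/5}$. For a far
block, \eqref{L2} bounds the $L^2\to L^2$ norm. On its square we have
$|t-s|\ge L\ge C_0t_*$, so Proposition \ref{long} bounds the $L^1\to L^\infty$
norm. By the Riesz--Thorin theorem, its $L^{5/4}\to L^5$ norm is at most a
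constant times
\[
\Bigl(\frac{L\lambda^{8/5}\sigma^{4/5}}{\gamma^{1/2}}\Bigr)^{2/5}
\Bigl(\frac{\lambda^{3/2}\gamma^{1/2}}{\sigma L^{1/2}}\Bigr)^{3/5}
=\lambda^{8/5}(Lt_*)^{1/10}(\lambda\sigma^3)^{-3/50}
\lesssim\lambda^{8/5}(Lt_*)^{1/10},
\]
where we used \eqref{param}. Summing over dyadic $L<1$ and adding the near
family, we obtain $\|U\|^2\lesssim\lambda^{8/5}t_*^{1/10}$.
\end{proof}

\subsection{Summation over the layers}
The weights $\e_I$ satisfy, uniformly in $\alpha$ and in $x\ge0$,
\begin{equation}\label{schur}
\sum_{I\in\D:\ \alpha\in I}\e_I\lesssim1,\qquad\qquad
\sum_{I\in\D:\ x\in J_I}\e_I\lesssim1.
\end{equation}
Indeed, $\sigma\le1$ runs through powers of $\sqrt2$. The first sum has at most
one term for each $\sigma$, and $\gamma\sim\alpha$, so this term is comparable
to $\min(\alpha/\sigma,\sigma/\alpha)^{1/20}$. In the second sum we have
$\gamma=\sigma^2$ or $|\gamma-x|\le4\sigma^2$, which leaves $O(1)$ terms for
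each $\sigma$. Those with $\gamma\le8\sigma^2$ are $\lesssim\sigma^{1/20}$. The
others have $\gamma\sim x$, and are comparable to
$\min(x/\sigma,\sigma/x)^{1/20}$. Summing geometric series gives \eqref{schur}.

By \eqref{decomp}, the Cauchy--Schwarz inequality and the second bound in
\eqref{schur},
\[
\|(u-u_{I_\infty})(t)\|^2_{L^\infty(\Omega_2)}
\lesssim\sum_{I\in\D}\e_I^{-1}M_I(t)^2.
\]
We take the $L^{5/2}([0,1])$ norm and apply Proposition \ref{layer}. Then the
first bound in \eqref{schur}, with $\alpha=\alpha_k(\theta)$, gives
\[
\|u-u_{I_\infty}\|^2_{L^5([0,1],L^\infty(\Omega_2))}
\lesssim\lambda^{8/5}\sum_{I\in\D}\e_I\|c^I\|^2\lesssim\lambda^{8/5}\|c\|^2.
\]
This proves \eqref{goal}, and with it Theorem \ref{main}.\qed

\begin{rmq}
Proposition \ref{layer} has no gain only when $\sigma\sim\gamma$. The thinnest
layers of this kind have $\gamma\sim h^{1/3}$, which is the distance to the
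boundary at which the counterexample of \cite{ILPc} is placed.
\end{rmq}

\end{document}
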